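\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\T}{\mathcal{T}}
\newcommand{\reach}{\leadsto}

\title{Nearly Optimal Reachability Labels for Directed Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study reachability queries in directed planar graphs that must be answered
from the labels of the two queried vertices alone. We show that labels of
$O(\lg n\,\lg\lg n/\lg\lg\lg n)$ bits suffice for every directed planar graph
with $n$ vertices. The labels are computed deterministically in polynomial time
and decoded in polylogarithmic time. To our knowledge this is the first
improvement on the $O(\lg^2 n)$ bits obtained by Thorup in 2001. It is within a
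factor $o(\lg\lg n)$ of the $\lg n$ lower bound. Whether $O(\lg n)$ bits suffice
remains open.
\end{abstract}

\section{Introduction}

Suppose a flood has turned the roads around you into a maze of closed and one-way
streets, and there is no map server to consult. You know your own address and the
address of a shelter. Can you get there? If addresses are designed well, the two
of them contain the answer. The question is how long they have to be.

This is the \emph{reachability labeling problem}. An encoder sees a directed graph
and gives each vertex a bit string, its \emph{label}. A decoder sees the labels of
two vertices $a$ and $b$, but not the graph, and must say whether there is a path
from $a$ to $b$. Distinct vertices of an acyclic graph need distinct labels, so
about $\lg n$ bits are necessary.

For planar graphs, Thorup~\cite{Thorup} gave labels of $O(\lg^2 n)$ bits. He
decomposes the graph recursively along separators that consist of a few directed
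paths. At each of the $O(\lg n)$ levels, a vertex stores its \emph{connections} to
the separator, which are positions on these paths and take $O(\lg n)$ bits each.
The same design underlies his approximate distance oracle and the vertex-label
oracle of Mozes and Skop~\cite{MozesSkop}. (There, ``label'' means a type of
facility, not an address.) It has remained open whether a label really needs a
full word for every level; see~\cite{BMT}.

\paragraph{Our results and approach}
We show that it does not. Every directed planar graph has reachability labels of
$O(\lg n\,\lg\lg n/\lg\lg\lg n)$ bits (Theorem~\ref{thm:main}). This is less than
one \emph{bit} per level times $\lg\lg n$. The proof is self-contained apart from
Thorup's reduction to layered graphs.

We keep Thorup's separators but do not store the connections. Instead we follow a
connection as it moves up the decomposition, and call the moving object a
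\emph{token}. Three facts make tokens cheap.

First, tokens do not multiply. A connection at one level either continues a single
connection of the level below, or its path passes through one of $O(1)$ special
vertices of the level. Thus a vertex holds $O(1)$ tokens at a time, and all
vertices together start only $O(1)$ essentially different tokens at each node of
the decomposition.

Second, tokens that travel together keep their left-to-right order. This order can
be recovered from $O(1)$ bits per level and one final rank.

Third, a token may have to be compared with other tokens at every level of its
life, but all comparisons with tokens that outlive it are decided by $O(1)$
thresholds in this order.

A token that lives for $\ell$ levels should therefore cost about $\ell$ bits. The
remaining obstacle is that a short-lived token cannot afford to name a place among
many long-lived ones. We overcome it by treating each scale of lifetimes
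separately, and this is the only source of the factor beyond $\lg n$.

\section{Related Work}

Labeling schemes were introduced for adjacency queries~\cite{KNR} and have been
studied extensively for distances~\cite{GPPR}. For reachability in general directed
graphs, labels need $\Theta(n)$ bits~\cite{DGJ}.

For planar graphs, $O(\lg n)$ bits were known in special cases.
Kameda~\cite{Kameda} showed that two depth-first orders decide reachability in an
acyclic plane graph whose single source and single sink share a face. Blake, Micek
and Trotter~\cite{BMT} obtained $O(\lg n)$ bits for planar graphs with a single
source, by bounding the Boolean dimension of the corresponding posets. They record
the general case as open, with Thorup's bound as the best known. The related
question of Ne\v{s}et\v{r}il and Pudl\'ak~\cite{NP}, whether planar posets have
bounded Boolean dimension, dates from 1989.

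More is known when a query may consult a central data structure. Holm, Rotenberg
and Thorup~\cite{HRT} answer reachability queries in planar graphs in constant time
and linear space. Le and Wulff-Nilsen~\cite{LeWN} reduced the space of Thorup's
approximate distance oracles. Exact distance oracles of almost linear size can be
built in almost linear time~\cite{MozesPrigan}, and in undirected graphs exact
oracles extend to nearest-facility queries~\cite{EFW}. These structures follow
pointers through shared memory and do not give short labels.

We use several ideas from earlier work. Layering and separators made of directed
paths are due to Thorup~\cite{Thorup}. As in~\cite{KMS,MozesSkop}, all our
separators come from one dual spanning tree. Holm et al.~\cite{HRT} summarize the
connection of a vertex to the boundary of a region by a constant number of extreme
vertices, and pass these from region to region; tokens are a refinement of that
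idea. Rightmost paths, and certifying non-reachability by a left-to-right order, go
back to Kameda and are central in the dimension theory of planar
posets~\cite{BMT,BHMST}. Lemma~\ref{lem:left} is in that spirit.

\section{Preliminaries}\label{sec:prelim}

Graphs and paths are directed, except that a \emph{tree path} in a spanning tree
ignores directions. We write $u\reach v$ if there is a path from $u$ to $v$,
possibly with no arcs. Vertices on a path are compared by their order along it,
and all but its two ends are \emph{inner}. We write $P[u,v]$ for a subpath and
$\circ$ for concatenation. In an acyclic graph, a concatenation of paths is again a
simple path.

A \emph{disk} is an acyclic graph embedded in a closed topological disk whose
boundary circle is a simple cycle of the underlying undirected graph. A \emph{side}
is a maximal directed path on the boundary. A side is a \emph{floor} if the disk
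lies on its left, and a \emph{ceiling} if the disk lies on its right. Floors run
counterclockwise. If a side is drawn from left to right, the disk is above a floor
and below a ceiling. The Jordan curve theorem gives the following.

\begin{proposition}\label{prop:cross}
Let $p_1,p_2,p_3,p_4$ be distinct boundary vertices of a disk, in cyclic order. If
$p_1\reach p_3$ and $p_2\reach p_4$, then the two paths meet, and hence
$p_1\reach p_4$ and $p_2\reach p_3$.
\end{proposition}

Let $S$ be a floor with first vertex $s$. We order the paths that start at $s$ from
left to right, imagining that they enter $s$ from outside the disk. Let $P$ and
$P'$ be two such paths whose longest common prefix ends at $u$ and enters it by
$e$. Then $P$ is \emph{right of} $P'$ if $P'$ stops at $u$ and $P$ does not, or if
both continue and the next arc of $P$ is met first when turning counterclockwise
around $u$ from $e$. This is a lexicographic, hence total, order.

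For a vertex $v$ reachable from $S$, let $W_S(v)$ be the rightmost path from $s$ to
$v$. Two properties are immediate from the definition and acyclicity.
\begin{itemize}
\item[(W1)] If $z$ lies on $W_S(v)$, then $W_S(z)$ is a prefix of $W_S(v)$.
\item[(W2)] $W_S(v)$ follows $S$ up to the last vertex of $S$ that reaches $v$, and
does not meet $S$ again. We call this vertex the \emph{position} of $v$ on $S$, and
the rest of $W_S(v)$, starting at the position, the \emph{wire} of $v$. If $v$ has
a later position than $v'$, then $W_S(v)$ is right of $W_S(v')$.
\end{itemize}

\section{Thorup's Layers and a Decomposition into Disks}\label{sec:decomp}

This section contains the standard part of the construction, arranged in the form
that we need later.

\subsection{Layered graphs}

We contract every strongly connected component and give its vertices a common
label. We treat weakly connected components separately, storing the name of the
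component in the label. So we may assume that the graph is connected and acyclic.

\begin{lemma}[Thorup~\cite{Thorup}]\label{lem:layers}
The vertices of a connected acyclic planar graph $G$ can be partitioned into layers
$L_0,L_1,\dots$ such that:
\begin{enumerate}
\item Every path lies in $L_i\cup L_{i+1}$ for some $i$.
\item For every $i$ there is an acyclic planar graph $G_i$ that consists of
$G[L_i\cup L_{i+1}]$ and at most one further vertex, which is a source or a sink.
It has a rooted spanning tree in which every tree path from the root is a union of
at most two directed paths.
\end{enumerate}
\end{lemma}

Here $L_0$ is the set of vertices reachable from an arbitrary vertex. For odd $i$,
$L_i$ consists of the new vertices that reach an earlier layer, and for even $i>0$,
of the new vertices reachable from an earlier layer. The further vertex of $G_i$ is
the contraction of the earlier layers.

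No path passes through a source or a sink. Hence it suffices for a vertex of $L_i$
to store $i$ and its labels in $G_{i-1}$ and $G_i$. From now on $G$ is one of the
graphs $G_i$, without parallel arcs. We may assume that it has at least one arc.

Embed $G$, put a new vertex in every face, and add an arc from every corner of the
face to that vertex. The new vertices are sinks, so $G$ stays acyclic and
reachability among the old vertices is unchanged. Every face is now a triangle with
three distinct vertices. Attach the new vertices to the spanning tree as leaves,
and call the resulting tree $T$. Every tree path of $T$ is a union of at most six
directed paths. Finally, add a non-tree copy $e_0$ parallel to an arc $e$ of $T$,
and make the face between $e$ and $e_0$ the outer face. Now $G$ is a disk with
$O(n)$ vertices.

\subsection{The recursive decomposition}

We build disks by two operations. A \emph{join} takes two disks and identifies a
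boundary arc of one with a boundary arc of the other. A \emph{fold} takes one disk
and identifies two boundary paths of equal length whose only common vertex is the
first vertex of both or the last vertex of both. In either operation, one of the
two identified paths lies on a ceiling and the other on a floor.

\begin{lemma}\label{lem:decomp}
There is a rooted tree $\T$ of height $h=O(\lg n)$ with a disk $D_t$ for each node
$t$, such that:
\begin{enumerate}
\item The disk of the root is $G$, and the disks of the leaves are the triangles
of $G$.
\item The disk of an internal node is a join of the disks of its two children, or a
fold of the disk of its only child.
\item Every $D_t$ has $O(1)$ sides.
\end{enumerate}
\end{lemma}

\begin{proof}
The arcs outside $T$ form a spanning tree $T^*$ of the dual graph, of maximum
degree three, in which the outer face is a leaf. A \emph{piece} is a set of
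triangles that is connected in $T^*$. Its \emph{chords} are the arcs of $T^*$ that
leave it. Every piece has at least one chord.

Starting from the set of all triangles, split pieces in two by deleting an edge of
$T^*$, until single triangles remain. If a piece has at most three chords, choose an
edge that leaves at most $3/4$ of its triangles on each side. If it has four
chords, choose an edge that leaves two of them on each side. Both choices exist
because the degree is at most three. Pieces never have more than four chords, and
the depth of the recursion is $O(\lg n)$.

Bottom-up, we give each piece a disk that consists of its triangles, and whose
boundary consists of its chords and, between consecutive chords, copies of simple
tree paths of $T$. A triangle has this form. To merge two pieces, first join their
disks along their common chord. Between consecutive chords, the boundary is now a
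concatenation of at most three simple tree paths. Wherever two consecutive ones
leave their common vertex along the same subpath of $T$, fold the two copies of that
subpath onto each other, one maximal directed part at a time. After $O(1)$ folds,
each concatenation has become a simple tree path.

Each fold yields a disk, because a chord remains on the boundary and a chord is not
a loop. All these disks map to $G$ with directions preserved, so they are acyclic.
Their boundaries consist of $O(1)$ chords and simple tree paths, so they have $O(1)$
sides. At the root, the boundary consists of $e_0$ and $e$, and the two copies of
every other arc have been identified. So the disk of the root is $G$. Making each
join and each fold a node gives $\T$.
\end{proof}

Each vertex $v$ of $G$ chooses a leaf of $\T$ that contains it. The \emph{nodes of
$v$} are this leaf and its ancestors. We also write $v$ for the image of the chosen
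copy in the disks of these nodes. A path in any $D_t$ maps to a path in $G$.

\section{The Reachability Labels}\label{sec:labels}

\subsection{Wires under one gluing}

Fix an internal node $t$. Let $\hat D$ be the disjoint union of the disks of its
children. Let $Q^c$ and $Q^f$ be the ceiling path and the floor path that are
identified, and let $Q$ be their image in $D_t$. An inner vertex $y$ of $Q$ has
preimages $y^c$ and $y^f$, and it lies in the interior of $D_t$, so it takes part in
no later identification. The arcs off $Q$ that come from $y^c$ are \emph{below} $Q$,
and those from $y^f$ are \emph{above} $Q$. In counterclockwise order around $y$ we
see the entering arc of $Q$, the arcs below, the leaving arc of $Q$, and the arcs
above. Consequently:
\begin{itemize}
\item[(W3)] For a path that enters $y$ from below or along $Q$, continuing along $Q$
is right of both leaving above and stopping. The arcs above are ordered as they are
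for a path that enters $y^f$ along its floor.
\end{itemize}

The \emph{corners} of $\hat D$ are the ends of its sides and the ends of $Q^c$ and
$Q^f$. They cut the boundary into $O(1)$ \emph{segments}. For every segment $\Sigma$
and corner $c$, consider the last vertex of $\Sigma$ that reaches $c$ in $\hat D$,
and the first vertex of $\Sigma$ that $c$ reaches, when they exist. The images of
these vertices and of the corners are the \emph{special vertices} of $t$. The
special vertices of a leaf are its three vertices. Every node has $O(1)$ special
vertices. If two paths of $\hat D$ diverge at a vertex whose image is not special,
the gluing does not change which one is right of the other.

Let $B$ be the part of the boundary that leads counterclockwise from the first
vertex of $Q^c$ to its last vertex. For an inner vertex $y$ of $Q$, let $g(y)$ be
the last vertex of $B$ that reaches $y^c$ in $\hat D$. As $y$ advances along $Q$,
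$g(y)$ never moves backward along $B$.

\begin{lemma}\label{lem:continue}
Let $S'$ be a floor of $D_t$, and let $b$ be a vertex of $\hat D$ whose image has
position $y'$ and wire $P'$ on $S'$. If $P'$ contains no special vertex of $t$, then
one of the following holds.
\begin{enumerate}
\item[(a)] The vertex $b$ has position $y'$ on a floor of $\hat D$, and $P'$ is the
image of its wire there.
\item[(b)] The vertex $b$ has position $y^f$ on the floor that contains $Q^f$, where
$y$ is an inner vertex of $Q$ and $g(y)=y'$. Moreover $P'=P_1\circ P_2$, where $P_1$
is the image of a path from $y'$ to $y^c$, and $P_2$ is the image of the wire of $b$
from $y^f$ and meets $Q$ only in $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $y'$ is not special, it is an inner vertex of a segment $\Sigma$ that lies
both on $S'$ and on a floor $S$ of $\hat D$. We use two observations.
\begin{enumerate}
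\item[(1)] No vertex of $\Sigma$ after $y'$ reaches a vertex of $P'$, because $y'$
is the position of $b$.
\item[(2)] If $y'$ reaches a corner $c$ in $\hat D$, then so does some vertex of
$\Sigma$ after $y'$, because the last such vertex is special and $y'$ is not.
\end{enumerate}

Suppose first that $P'$ is the image of a path of $\hat D$ that ends at $b$. By (1),
$y'$ is the position of $b$ on $S$. A path from $y'$ to $b$ that is further right in
$\hat D$ would be further right in $D_t$. So (a) holds.

Otherwise $P'$ meets $Q$, necessarily in inner vertices only. We claim that if $w$
lies on both $P'$ and $Q$, then $y'$ does not reach $w^f$ in $\hat D$. If it did, it
would reach the last vertex $c$ of $Q^f$, and by (2) so would some $y^*$ after $y'$
on $\Sigma$. The vertices $y',y^*,w^f,c$ are in counterclockwise order.
Proposition~\ref{prop:cross} gives $y^*\reach w^f$, contradicting (1).

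Next we show that for each vertex $w$ of $P'$ on $Q$, the prefix $P'[y',w]$ is the
image of a path from $y'$ to $w^c$. For the first such vertex this follows from the
claim. Suppose it holds for $w$, and let $w'$ be the next such vertex. By
acyclicity, $w'$ is after $w$ on $Q$. The path $P'$ does not leave $w$ above $Q$,
since by (W3) replacing $P'[w,w']$ with $Q[w,w']$ would give a path further right.
So $P'[w,w']$ is the image of a path that starts at $w^c$. By the claim, this path
ends at $w'^c$.

Let $y$ be the last vertex of $P'$ on $Q$, and split $P'$ at $y$ into $P_1$ and
$P_2$. Then $P_2$ is the image of a path to $b$ from $y^c$ or from $y^f$. It must be
$y^f$, or we would be in the first case. By (W3), the successor of $y$ on $Q$ does
not reach $b$. Hence $y^f$ is the position of $b$ on its floor. Again by (W3), $P_2$
is the image of the rightmost path from there.

It remains to show that $g(y)=y'$. Otherwise, by (1), $g(y)$ lies after $\Sigma$ on
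$B$. The vertex $y'$ reaches the last vertex $q$ of $Q^c$, and by (2) so does some
$y^*$ after $y'$ on $\Sigma$. By acyclicity $g(y)\ne q$. Thus $y^*,g(y),q,y^c$ are
distinct and in counterclockwise order. Proposition~\ref{prop:cross} gives
$y^*\reach y^c$, contradicting (1).
\end{proof}

\subsection{Tokens}

Let $b$ be a vertex of $G$. For every node $t$ of $b$ and every floor $S'$ of $D_t$
from which $b$ is reachable, $b$ \emph{holds} one \emph{backward token} on $S'$. The
token has an \emph{anchor}, which is a vertex on the wire of $b$. Tokens are defined
bottom-up.
\begin{itemize}
\item If the wire contains a special vertex of $t$, a new token is \emph{born},
anchored at the first such vertex. This is always the case at a leaf.
\item Otherwise Lemma~\ref{lem:continue} names a floor of the child, and the token
that $b$ held on that floor \emph{continues} to $S'$. Its anchor is replaced by its
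image, which lies on the new wire.
\end{itemize}
The position and wire of a token are those of its anchor. By (W1), the position is
that of the holder, and the wire is a prefix of the holder's wire. In particular,
(a) and (b) also describe how the wire of a continuing token changes.

The position of a token determines the only floor to which it can continue. This is
the floor that contains the position in case (a), and the floor that contains $g(y)$
in case (b). Hence the nodes at which a token is \emph{alive} form an upward path
of $\T$, from its birth node to its \emph{last node}. The number of these nodes is
its \emph{length}. The whole history of a token is determined by its birth node, its
anchor and floor at birth, and its last node. We identify tokens, held by different
vertices, that agree in these data. We record two consequences.
\begin{itemize}
\item[(T1)] The tokens held by one vertex have total length $O(h)$.
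\item[(T2)] Only $O(1)$ tokens have a given birth node and a given last node.
\end{itemize}

The \emph{list} of a floor $S$ of $D_t$ consists of all tokens alive on $S$, sorted
from left to right by the paths $W_S$ to their anchors. Ties are broken by a fixed
order on all tokens. By (W2), a list is sorted by position.

\begin{lemma}\label{lem:blocks}
Every list at a non-root node can be cut into $O(1)$ intervals, called
\emph{blocks}, such that the tokens of a block that continue all go to the same
list, and appear there in the same relative order.
\end{lemma}

\begin{proof}
Use the notation of the gluing at the parent. Make one block for the tokens
positioned at each corner. None of them continues. Make one block for the inner
vertices of each segment other than $Q^f$. Group the inner vertices $y^f$ of $Q^f$
according to the corner, or the interior of a segment, that contains $g(y)$. Since
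$g$ is monotone, these are $O(1)$ intervals. In each block the next floor is fixed.

In case (a), positions and wires are unchanged and contain no special vertex, so the
order is preserved. Consider two tokens in case (b), with positions $y_1\le y_2$ on
$Q$ and anchors $z_1,z_2$, that continue to $S'$. If $y_1=y_2$, both new paths begin
with $W_{S'}(y_1)$, and by (W3) they compare as the old wires did. If $y_1<y_2$,
follow $W_{S'}(z_1)$ to $y_1$, then $Q$ to $y_2$, then the old wire of $z_2$. By
(W3), this path to $z_2$ is right of $W_{S'}(z_1)$. Hence so is $W_{S'}(z_2)$.
\end{proof}

Reversing all arcs exchanges floors and ceilings, and preserves $\T$ and the special
vertices. The backward tokens of the reversed graph are called \emph{forward
tokens}. A forward token of $a$ lives on a ceiling. Its position is the first vertex
of the ceiling that $a$ reaches, and its wire leads from its anchor to that
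position. The anchor is reachable from $a$. Every statement about backward tokens
has a reversed version for forward tokens.

\subsection{Comparing tokens}

A forward token $\alpha$ and a backward token $\beta$ \emph{meet} at a node $t$ if
both are alive at $t$, the parent of $t$ is a fold, and their positions are $x^c$
and $y^f$ for inner vertices $x,y$ of the folded path $Q$. Let $z_\alpha$ and
$z_\beta$ be their anchors. If $x\le y$, the fold creates a path from $z_\alpha$ to
$z_\beta$. The next lemma says what the opposite outcome implies, at any later time
at which both tokens are alive.

\begin{lemma}\label{lem:left}
Let $\alpha$ and $\beta$ meet at $t$ with $y<x$. Let both be alive at a proper
ancestor $r$ of $t$, where $\beta$ is on the floor $S$. Suppose that $z_\alpha$ does
not reach $z_\beta$ in $D_r$. Then for every vertex $w$ of $D_r$ that is reachable
both from $z_\alpha$ and from $S$, the path $W_S(w)$ is right of $W_S(z_\beta)$.
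\end{lemma}

\begin{proof}
Both tokens continue through the fold by case (b) of Lemma~\ref{lem:continue}, and
later steps only extend their wires. So the following holds in $D_r$. The path
$W=W_S(z_\beta)$ enters $y$ from below or along $Q$, and then leaves above or stops.
The wire $A$ of $\alpha$ leads from $z_\alpha$ through $x$ to a boundary vertex
$x^*$. Its part before $x$ avoids the inner vertices of $Q$, and it enters $x$ from
below unless $z_\alpha=x$. It leaves $x$ along $Q$ or above.

Let $s$ be the first vertex of $S$, and let
\[
\Gamma=W[s,y]\circ Q[y,x]\circ A[x,x^*].
\]
Close $\Gamma$ to a Jordan curve by returning from $x^*$ to $s$ outside the disk. By
(W3), $\Gamma$ is right of $W$, and the two diverge at $y$.

The vertex $z_\alpha$ reaches no vertex of $W[s,y]$, since it does not reach
$z_\beta$. Therefore $A[z_\alpha,x]$ meets $\Gamma$ only in $x$. At $x$, the arcs
below $Q$ are on the right of $\Gamma$. So either $z_\alpha=x$, or $z_\alpha$ lies
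strictly on the right of $\Gamma$.

It suffices to find some path from $s$ to $w$ that is right of $W$. If $w$ is
reachable from a vertex of $\Gamma$ after $y$, follow $\Gamma$ to that vertex and
continue to $w$. This path diverges from $W$ at $y$, to the right.

Otherwise a path from $z_\alpha$ to $w$ avoids $\Gamma$ altogether, so $w$ lies
strictly on the right of $\Gamma$. Take any path from $s$ to $w$, and let $u$ be its
last vertex on $\Gamma$. Then $u$ lies on $W[s,y]$, and the path leaves $u$ on the
right of $\Gamma$. Replace its prefix by $\Gamma[s,u]$. The result is right of
$\Gamma$, and hence right of $W$.
\end{proof}

Let $\alpha$ be a forward token with last node $r$, and let $X$ be a set of backward
tokens. We define $O(1)$ \emph{pivots of $\alpha$ in $X$}, some of which may not
exist.
\begin{itemize}
\item For each floor $S$ of $D_r$, the \emph{side pivot} is the leftmost token of
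$X$ in the list of $S$ whose anchor is reachable from $z_\alpha$ in $D_r$.
\item Suppose that the parent of $r$ is a fold and $\alpha$ has position $x^c$ for
an inner vertex $x$ of the folded path. The \emph{fold pivot} is the leftmost token
of $X$, in the list of the floor containing $Q^f$, whose position is $x^f$ or later.
\end{itemize}

Now let $\alpha$ meet $\beta\in X$ at $t$, and suppose that $\beta$ is alive at $r$.
Let $\pi$ be the fold pivot if $r=t$. Otherwise let $\pi$ be the side pivot for the
floor on which $\beta$ is at $r$. The \emph{test} of this meeting \emph{succeeds} if
$\pi$ exists and $\beta$ is not left of $\pi$ in their list at $r$.

\begin{lemma}\label{lem:test}
If $x\le y$, the test succeeds. If the test succeeds, then $z_\alpha\reach z_\beta$
in $G$.
\end{lemma}

\begin{proof}
If $r=t$, the test succeeds exactly when $x\le y$, because lists are sorted by
position. Let $r\ne t$. If $x\le y$, then $z_\alpha\reach z_\beta$ in $D_r$, so
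$\beta$ is a candidate for the pivot and the test succeeds. If $z_\alpha$ does not
reach $z_\beta$ in $D_r$, then $y<x$. By Lemma~\ref{lem:left} every candidate is
right of $\beta$, and the test fails.
\end{proof}

When two tokens meet, one of them is alive at the last node of the other. If $\beta$
ends strictly before $\alpha$, we use the reversed test, which compares $\alpha$ with
a pivot of $\beta$. Lemma~\ref{lem:test} holds for it as well.

\subsection{Encoding the lists}

A test needs the order of two tokens in a list. We encode this order inside a part
of $\T$, and only for comparisons with a limited number of tokens.

\begin{lemma}\label{lem:codes}
Let $\Omega$ consist of a node of $\T$ and its descendants within $k$ levels. Let
$N$ backward tokens be \emph{marked}. Every backward token alive at a node of
$\Omega$ can be given a code of $O(k+\lg(N+2))$ bits with the following property.
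If two tokens are in the same list at a node of $\Omega$ and at least one is marked,
then their order in that list is determined by their codes and the depth of the
node. The same holds for forward tokens.
\end{lemma}

\begin{proof}
Regard each list at the top node of $\Omega$ as one block, and use
Lemma~\ref{lem:blocks} for the other lists. Call a block \emph{final} if it is at
the top node or if none of its tokens continues.

Working bottom-up, we keep tokens in the lists as \emph{ghosts} after their lives
end. All entries of a non-final block are passed to the list that receives its
continuing tokens. The entries that precede the first continuing token are inserted,
as ghosts, directly before it. Every other run of non-continuing entries is inserted
directly after the continuing token that precedes it. A ghost joins the block of the
token next to which it was inserted. Blocks remain intervals, and the entries of a
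non-final block appear at the parent in a common list and in the same order.

Every token now has a trajectory that ends in a final block. For each level, its code
stores the index of its block within its list, or a blank if the trajectory does not
visit that level. The code also stores the number $2j+\epsilon$, where $j$ counts the
marked entries before the token in its final block, and $\epsilon$ is $1$ if the
token is marked and $0$ otherwise.

To compare two tokens, read their block indices upward from the given depth. At the
first difference they are in different blocks of one list, and the indices give the
order. If there is no difference, they end in the same final block. Since one of
them is marked, their numbers give the order.
\end{proof}

\subsection{The labeling scheme}

Fix an integer $\rho\ge2$. The \emph{class} of a token is the least integer $c\ge0$
such that its length is at most $\rho^c$. A \emph{$c$-window} consists of a node
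whose depth is $j\rho^c$, for some integer $j$, together with its descendants of
depth less than $(j+2)\rho^c$. The \emph{home} of a token of class $c$ is the
$c$-window that contains its last node and has $j=\lfloor d/\rho^c\rfloor$, where $d$
is the depth of that node. The home contains the whole life of the token.

Let $\Omega$ be a $c$-window, and call the tokens whose home is $\Omega$
\emph{local}. Since $\Omega$ has $2^{O(\rho^c)}$ nodes, (T2) shows that there are
$2^{O(\rho^c)}$ local tokens. Mark every local token, and mark its pivots in the set
of all tokens of the opposite direction. Lemma~\ref{lem:codes} then gives codes of
$O(\rho^c)$ bits.

Every token of class at least $c$ that is alive at a node of $\Omega$ gets a
\emph{record} for $\Omega$, which contains:
\begin{enumerate}
\item its own code;
\item if it is local, the codes of its pivots in the set of all tokens of the
opposite direction;
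\item if its last node is in $\Omega$, the codes of its pivots in the set of local
tokens of the opposite direction.
\end{enumerate}
All these pivots are marked, and a record has $O(\rho^c)$ bits.

\paragraph{The label}
The label of a vertex $v$ contains $h$, $\rho$, and the following.
\begin{enumerate}
\item The path from the root of $\T$ to the leaf of $v$.
\item For every node of $v$ and every special vertex $z$ of that node, two bits that
say whether $v\reach z$ and whether $z\reach v$ in $G$.
\item For every node of $v$ and every side of its disk, $O(1)$ bits. They say whether
$v$ holds a token on that side, whether the token is born there or which token of the
child it continues, and whether its position is an inner vertex of a path folded at
the parent.
\item All records of the tokens that $v$ holds.
\end{enumerate}
Items 3 and 4 are stored twice, once for the given embedding and once for its mirror
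image. Reflection exchanges floors and ceilings and preserves $\T$ and the special
vertices. Item 3 determines the life, class and home of every token of $v$, so the
records can be stored in a fixed order and in fields of fixed length.

\paragraph{The query}
Given the labels of $a$ and $b$, the decoder finds their common nodes from item 1.
It answers \emph{yes} if a special vertex $z$ of a common node satisfies
$a\reach z\reach b$. In each of the two embeddings, it also finds from item 3 all
meetings of a forward token of $a$ with a backward token of $b$. It answers
\emph{yes} if the test of some meeting succeeds. Otherwise it answers \emph{no}.

A test is evaluated as follows. By symmetry, suppose that $\beta$ is alive at the
last node $r$ of $\alpha$. If the class of $\alpha$ is at most that of $\beta$, let
$\Omega$ be the home of $\alpha$ and let $X$ be the set of all backward tokens.
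Otherwise let $\Omega$ be the home of $\beta$ and let $X$ be the set of its local
backward tokens. In both cases $r\in\Omega$, $\beta\in X$, and both tokens have
records for $\Omega$. The record of $\alpha$ contains the code of the required pivot
in $X$, if that pivot exists. The pivot is marked, so Lemma~\ref{lem:codes} compares
it with $\beta$.

\begin{lemma}\label{lem:correct}
The decoder answers yes if and only if $a\reach b$ in $G$.
\end{lemma}

\begin{proof}
If a test succeeds, then $a\reach z_\alpha\reach z_\beta\reach b$ by
Lemma~\ref{lem:test}. So every positive answer is correct.

Conversely, suppose that $a\reach b$. Let $t$ be the lowest common node of $a$ and
$b$ such that $a\reach b$ in $D_t$. If some path from $a$ to $b$ in $D_t$ contains a
special vertex of $t$, the decoder answers yes. Assume that none does. Then $t$ is
not a leaf, and we use the notation of its gluing.

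Take a path from $a$ to $b$ in $D_t$. Since $a$ does not reach $b$ in $\hat D$, the
path meets $Q$, and it does so in inner vertices only. Hence $t$ is a fold. Let $u$
and $v$ be the first and last vertices of the path on $Q$. By acyclicity $u\le v$. In
$\hat D$, the vertex $a$ reaches a copy of $u$, and a copy of $v$ reaches $b$. These
copies do not both lie on $Q^c$, or both on $Q^f$, because $a$ does not reach $b$ in
$\hat D$. Passing to the mirror image if necessary, we have $a\reach u^c$ and
$v^f\reach b$.

So $a$ holds a forward token on the ceiling that contains $Q^c$, positioned at $u^c$
or earlier. Likewise $b$ holds a backward token on the floor that contains $Q^f$,
positioned at $v^f$ or later. Both positions are inner vertices of $Q$, since
otherwise an end of $Q$, which is special, would lie on a path from $a$ to $b$. The
two tokens therefore meet at the child of $t$, with $x\le u\le v\le y$. By
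Lemma~\ref{lem:test} their test succeeds.
\end{proof}

\begin{lemma}\label{lem:size}
Every label has $O\bigl(h(\rho+\log_\rho h)\bigr)$ bits.
\end{lemma}

\begin{proof}
Items 1--3 take $O(h)$ bits. Consider a token of length $\ell$ and class $c'$. For
each $c\le c'$, it is alive in $O(1+\ell/\rho^c)$ of the $c$-windows, so its records
for them take $O(\rho^c+\ell)$ bits. Since $\rho^{c'}\le\rho\ell$ and
$c'=O(1+\log_\rho h)$, the sum over $c$ is $O(\ell(\rho+\log_\rho h))$. The lemma
follows from (T1).
\end{proof}

Choose $\rho=\max\{2,\lceil\sqrt{\lg h}\,\rceil\}$, so that
$\rho+\log_\rho h=O(\lg h/\lg\lg h)$. The tree $\T$ has $O(n)$ nodes, rightmost paths
are found by depth-first search, and by (T2) there are $O(nh)$ tokens. So the labels
can be computed in polynomial time. A query performs $O(h)$ tests on strings of
polylogarithmic length. Together with the reduction of Section~\ref{sec:decomp},
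which adds $O(\lg n)$ bits and doubles the rest of the label, we obtain the main
theorem.

\begin{theorem}\label{thm:main}
Directed planar graphs with $n$ vertices have a reachability labeling scheme with
labels of
\[
O\!\left(\frac{\lg n\,\lg\lg n}{\lg\lg\lg n}\right)
\]
bits. The labels are computed deterministically in polynomial time, and a query is
answered from two labels in polylogarithmic time.
\end{theorem}

\section{Concluding Remarks}

We have reduced the length of planar reachability labels from $O(\lg^2 n)$ to
$\lg^{1+o(1)}n$ bits. We have not reached $O(\lg n)$. The loss occurs only in
Lemma~\ref{lem:size}, where a long token stores its rank among the shorter ones once
for every class. Our decoder does more than compare two vertices in a few linear
orders, so the result does not settle the question of Ne\v{s}et\v{r}il and Pudl\'ak.

\paragraph{Related problems}
The theorem extends to graphs embedded on a surface of Euler genus $g$, at an
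additive cost of $O(g\lg n)$ bits. The layering of Lemma~\ref{lem:layers} only takes
minors, so it does not increase the genus. For any spanning tree there are $O(g)$
fundamental cycles whose removal leaves a planar graph~\cite{Eppstein}, and in a
layered graph their vertices are covered by $O(g)$ directed paths. For each of these
paths, a vertex stores the first vertex that it reaches and the last vertex that
reaches it. Theorem~\ref{thm:main} handles the remaining planar graph.

It would be interesting to compress in the same way the connections that are used for
approximate distances~\cite{Thorup,MozesSkop}. There a vertex has $O(1/\epsilon)$
connections to each separator path, and passing them from one level to the next
accumulates error. We do not know an analogue of Lemma~\ref{lem:continue} in that
setting.

\end{document}
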